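\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\U}{\mathcal U}
\newcommand{\I}{\mathcal I}
\newcommand{\A}{\mathcal A}
\newcommand{\NN}{\mathcal N}
\newcommand{\kk}{\mathbf k}
\DeclareMathOperator{\comm}{Comm}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\diag}{diag}
\numberwithin{equation}{section}

\title[Lower central quotients of unitriangular groups]{The number of conjugacy classes in the lower central quotients of unitriangular groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For all $n$ and $c$, and in every characteristic, we determine the exact order of growth in $q$ of the number of conjugacy classes in the largest quotient of class $c$ of the unitriangular group $U_n(q)$. The exponent is attained by a block construction of Higman's type, and we evaluate it asymptotically for every ratio $n/c$. It is $n^2/12+O(n)$ for $c\ge 7n/12$, and it is asymptotic to $(2-\sqrt3)nc$ when $c$ and $n/c$ are both large.
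\end{abstract}

\maketitle

\section{Introduction}

Write $U_n(q)$ for the group of $n\times n$ upper unitriangular matrices over $\F_q$, and $\kk(G)$ for the number of conjugacy classes of a finite group $G$. The terms of the lower central series of $U_n(q)$ are the subgroups $U_{n,c}(q)$ of matrices whose first $c$ superdiagonals vanish. This paper is about the quotients
\[G_{n,c}(q):=U_n(q)/U_{n,c}(q),\qquad 1\le c\le n-1.\]
The group $G_{n,c}(q)$ has nilpotency class $c$, and $G_{n,n-1}(q)=U_n(q)$. The study of these class numbers begins with \cite{Higman}.

\begin{thm}[Higman]
As $n\to\infty$,
\[q^{n^2/12+o(n^2)}\le\kk(U_n(q))\le q^{n^2/4+o(n^2)}.\]
\end{thm}

Vera-L\'opez and Arregi \cite{VA92} lowered the constant $1/4$ to $1/6$. Soffer \cite{Soffer} lowered it below $7/44$, and conjectured that $1/12$ is the truth. For fixed $n$, a lower bound of order $q^{\lfloor n(n+6)/12\rfloor}$ appears in \cite{VA03}, and it has the right order for $n\le16$ by the computations of \cite{VA03,PS}. Lim \cite{Lim1} conjectures an asymptotic formula with this exponent for all $n$. In \cite{Lim2} he shows that the characters attached to $3$-noncrossing set partitions give no larger exponent. Among the proper quotients, the class two groups $G_{n,2}(q)$ are well understood \cite{Marberg,FK}. We know of no conjectured exponent for general $c$.

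The lower bound of order $q^{n^2/12}$ comes from cutting $\{1,\dots,n\}$ into intervals, and the construction makes sense for every $c$. Let
\[g(y):=\sum_{i=0}^{y-1}\min(i,c)\]
be the number of pairs at distance at most $c$ in an interval of $y$ integers. Thus $|G_{n,c}(q)|=q^{g(n)}$. For a finitely supported sequence $d=(d_i)_{i\in\Z}$ of nonnegative integers, put
\[V(d):=\sum_i g(d_i+d_{i+1})-3\sum_i g(d_i),\]
and let $m(n,c)$ be the maximum of $V(d)$ over all such sequences with sum $n$. Our main result says that the construction is always optimal.

\begin{thm}\label{thm:main}
Let $1\le c\le n-1$ and $m=m(n,c)$. For every prime power $q$,
\[q^{m}\le\kk(G_{n,c}(q))\le 2^{g(n)-m}\,q^{m}.\]
Over every algebraically closed field, the commuting pairs in the corresponding quotient of the algebra of strictly upper-triangular matrices form a variety of dimension $g(n)+m$.
\end{thm}

The factor $2^{g(n)-m}$ does not depend on $q$, so this gives the exact order of growth in $q$. The bounds are also asymptotically sharp in the exponent whenever $q\to\infty$, however $n$ and $c$ vary. They do not determine the asymptotics when $q$ is fixed and $n\to\infty$; see \S\ref{ss:fixed}.

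Our second result evaluates the exponent. Define $\Phi(L):=L^2/12$ for $0<L\le12/7$. For $L>12/7$, define $\Phi(L)$ to be the largest of the following numbers whose range contains $L$, where $s$ is an integer:
\begin{align}
&\frac{s+3}{6}-\frac{(2s+12-3L)^2}{6(s+30)}, && \frac{4s+8}{7}\le L\le\frac{7s+18}{12}, && s\ge1,\label{eq:typeA}\\
&\frac{s}{6}+\frac{(3L-2s)^2}{6(18-s)}, && \frac{7s+18}{12}\le L\le\frac{4s+12}{7}, && 1\le s\le17.\label{eq:typeB}
\end{align}
These ranges tile the interval $[12/7,12]$, and they overlap beyond it.

\begin{thm}\label{thm:exponent}
Let $1\le c\le n-1$. The following hold, with absolute implied constants.
\begin{enumerate}
\item $m(n,c)=c^2\,\Phi(n/c)+O(n)$.
\item $m(n,n-1)=\lfloor n(n+6)/12\rfloor$.
\item $\beta_c\, n-O(c^2)\le m(n,c)\le\beta_c\, n$, where
\[\beta_c:=\max_{1\le y\le c}\frac{g(2y)-3g(y)}{y}=(2-\sqrt3)\,c+O(1).\]
\end{enumerate}
\end{thm}

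In particular, for large $q$ the group $G=G_{n,c}(q)$ has about $|G|^{2-\sqrt3}$ conjugacy classes when $1\ll c\ll n$, against about $|G|^{1/6}$ when $c=n-1$ is large. Higman's constant $1/12$ is already reached at class $7n/12$.

To prove the upper bound in Theorem~\ref{thm:main}, we study a general point $(X,Y)$ of a component of the commuting variety. The whole pencil $X+tY$ stays in that component, and this confines the centralizer of $X$ to a tangent space. Section~\ref{sec:jordan} uses this to bound the dimension of the component in terms of one cokernel, and then degenerates $X$ to a matrix of zeros and ones. Section~\ref{sec:strings} bounds the cokernel column by column. There are two competing estimates for each column, and the main difficulty is to combine them when the Jordan chains of $X$ are interleaved arbitrarily. Lemma~\ref{lem:records} does this by counting the occasions on which one chain sets a new record lead over another. Section~\ref{sec:proof} converts the resulting bound into a value of $V$, and Section~\ref{sec:exponent} proves Theorem~\ref{thm:exponent}.

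\section{Basic definitions and notation}

\subsection{Algebras}
We fix $n$ and $c$. Except when counting points, we work over an algebraically closed field $\F$ of any characteristic. Let $e_1,\dots,e_n$ be the standard basis of $\F^n$, let $F_p:=\spn\{e_1,\dots,e_p\}$, and let $e_{o,p}$ denote the matrix units. The letters $o$ and $p$ always stand for positions in $\{1,\dots,n\}$. Put
\[\U:=\spn\{e_{o,p}: o<p\},\qquad \I:=\spn\{e_{o,p}: p-o>c\},\qquad\A:=\U/\I.\]
Then $\dim\A=g(n)$ and $G_{n,c}(q)=1+\A(\F_q)$. The group $B$ of invertible upper-triangular matrices acts on $\U$ and $\I$ by conjugation.

Let $\comm(\A)$ be the variety of commuting pairs in $\A$. Burnside's lemma gives
\begin{equation}\label{eq:burnside}
\kk(G_{n,c}(q))=q^{-g(n)}\,|\comm(\A)(\F_q)|.
\end{equation}
It is convenient to lift to $\U$. Define
\[\mathcal C:=\{(X,Y)\in\U\times\U:[X,Y]\in\I\},\qquad K(X):=\{Y\in\U:[X,Y]\in\I\}.\]
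Then $\dim\mathcal C=\dim\comm(\A)+2\dim\I$.

\subsection{Counting points}
We pass from dimensions to point counts with the following form of \cite[Proposition~4.1]{CM}. It is stated there as an inequality between analytic rank and geometric rank.

\begin{prop}[Cohen--Moshkovitz]\label{prop:count}
Let $Z$ be the variety of zeros of a bilinear map defined over $\F_q$, in $M$ variables altogether. If $\dim Z=D$, then $|Z(\F_q)|\le 2^{M-D}q^D$.
\end{prop}

\subsection{Block decompositions}
The next bound is Higman's construction carried out in the quotient; compare also \cite{Rohrle}.

\begin{prop}\label{prop:lower}
We have $\kk(G_{n,c}(q))\ge q^{m(n,c)}$ and $\dim\comm(\A)\ge g(n)+m(n,c)$.
\end{prop}

\begin{proof}
Given $d$ with sum $n$, cut $\{1,\dots,n\}$ into consecutive blocks, the $i$th of size $d_i$. Let $\A_s$ be the span of those $e_{o,p}\in\A$ for which the block numbers of $o$ and $p$ differ by $s$. Then
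\[\sum_i g(d_i)=\dim\A_0,\qquad\sum_i g(d_i+d_{i+1})=2\dim\A_0+\dim\A_1,\]
so $V(d)=\dim\A_1-\dim\A_0$.

The quotient of $G_{n,c}(q)$ by $1+\A_{\ge2}$ has an abelian normal subgroup of order $q^{\dim\A_1}$ and index $q^{\dim\A_0}$, namely the image of $1+\A_{\ge1}$. This subgroup contains at least $q^{V(d)}$ conjugacy classes of the quotient. Similarly, the commuting pairs in $\A_{\ge1}$ are defined by $\dim\A_{\ge2}$ homogeneous equations. They therefore form a variety of dimension at least $2\dim\A_{\ge1}-\dim\A_{\ge2}=g(n)+V(d)$.
\end{proof}

\section{Jordan chains and conjugation}\label{sec:jordan}

\subsection{Levels}
Let $X\in\U$. The \emph{level} $a(p)$ of a position $p$ is the least $j$ such that $\ker X^j\cap F_p\not\subseteq F_{p-1}$. Thus
\[\dim(\ker X^j\cap F_p)=\#\{o\le p: a(o)\le j\},\]
and the level function $a$ carries the same information as the ranks of all the maps $X^j|_{F_p}$. Put
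\[d_j:=\#\{p:a(p)=j\},\qquad \nu:=\sum_j\binom{d_j}{2},\]
\[\NN:=\spn\{e_{o,p}:o<p,\ a(o)<a(p)\}.\]
The partition $d=(d_1\ge d_2\ge\cdots)$ is conjugate to the Jordan type of $X$. We call $X$ \emph{adapted} if $\ker X^j=\spn\{e_p:a(p)\le j\}$ for every $j$. An adapted matrix lies in~$\NN$.

A level function encodes a standard Young tableau, and the resulting stratification of $\U$ goes back to Spaltenstein \cite{Spal}. We need only the following fact about it.

\begin{lem}\label{lem:stratum}
Every $X\in\U$ is $B$-conjugate to an adapted matrix. The matrices with a given level function form a set of dimension at most $\dim\U-\nu$.
\end{lem}

\begin{proof}
By Gaussian elimination, $\ker X^{a(p)}$ contains a vector $v_p$ equal to $e_p$ plus a combination of the $e_o$ with $o<p$ and $a(o)>a(p)$. If $b$ is the matrix with columns $v_1,\dots,v_n$, then $b^{-1}Xb$ is adapted, and so lies in $\NN$. The free entries of $b$ and of $b^{-1}Xb$ are indexed by the pairs $o<p$ with $a(o)\ne a(p)$. There are $\dim\U-\nu$ such pairs.
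\end{proof}

\subsection{Pencils}
With $\NN$ fixed, define
\[Q(X):=\U\big/\bigl(\I+[X,\NN]+[X,[X,\U]]\bigr).\]
The proof of the next proposition uses two familiar ideas. Components of a commuting variety are stable under linear changes of the pair \cite{Premet,GR}. Also, a matrix of maximal rank in a linear space imposes first-order conditions on the whole space \cite{Flanders}.

\begin{prop}\label{prop:component}
For every irreducible component $\mathcal Z$ of $\mathcal C$ there is an adapted matrix $X$ such that, with $\nu$ and $\NN$ defined by the levels of $X$,
\[\dim\mathcal Z\le\dim\U+\dim\I+\dim Q(X)-2\nu.\]
\end{prop}

\begin{proof}
Consider the points of $\mathcal Z$ that lie on no other component, and at which all the ranks of $X^j|_{F_p}$ take their maximal values on $\mathcal Z$. They form a dense open set on which the level function $a$ is constant. This set is $B$-stable because $B$ is connected, so it contains a point whose first coordinate $X$ is adapted. By Lemma~\ref{lem:stratum} and the theorem on fiber dimensions,
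\begin{equation}\label{eq:fiber}
\dim\mathcal Z\le\dim\U-\nu+\dim K(X).
\end{equation}

We claim that
\begin{equation}\label{eq:KT}
K(X)\subseteq T:=\NN+[X,\U].
\end{equation}
The irreducible set $\{X\}\times K(X)$ passes through our point, so it lies in $\mathcal Z$. The additive group acts on $\mathcal C$ by $(X,Y)\mapsto(X+tY,Y)$ and preserves each component. Hence $(X+tY,Y)\in\mathcal Z$ for all $Y\in K(X)$ and $t\in\F$. By maximality, each $(X+tY)^j|_{F_p}$ has the same rank over $\F(t)$ as at $t=0$.

Work over the discrete valuation ring $\mathcal O=\F[t]_{(t)}$. The equality of ranks and the Smith normal form show that $e_p$ lifts to a vector $v_p(t)\in\mathcal O\otimes F_p$ killed by $(X+tY)^{a(p)}$. Scale it so that its $p$th coordinate is $1$. The matrix with columns $v_p(t)$ then has the form $b(t)=1+tZ+O(t^2)$ with $Z\in\U$. The vectors $v_p(t)$ with $a(p)\le j$ form a basis of $\ker(X+tY)^j$ over $\F(t)$, and so
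\[b(t)^{-1}(X+tY)\,b(t)\in\mathcal O\otimes\NN.\]
The coefficient of $t$ is $Y+[X,Z]$. This proves \eqref{eq:KT}.

Since $X\in\NN$, we have $[X,e_{o,p}]\in\NN$ whenever $o<p$ and $a(o)\le a(p)$. So $T$ is spanned by $\NN$ and the $[X,e_{o,p}]$ with $a(o)>a(p)$, which gives $\dim T\le\dim\U-\nu$. By \eqref{eq:KT}, the map $T\to\A$ sending $Y$ to $[X,Y]$ has kernel $K(X)$. Its cokernel is $Q(X)$. Therefore
\[\dim K(X)=\dim T-\dim\A+\dim Q(X)\le\dim\I+\dim Q(X)-\nu.\]
Substituting this in \eqref{eq:fiber} completes the proof.
\end{proof}

\subsection{Degeneration}
A \emph{string decomposition} for $a$ is a partition of $\{1,\dots,n\}$ into sets $\alpha=\{\alpha_1<\alpha_2<\cdots\}$, called \emph{strings}, such that $a(\alpha_i)=i$. Exactly $d_j$ of the strings have at least $j$ elements. The \emph{matrix} of the decomposition sends $e_{\alpha_i}$ to $e_{\alpha_{i-1}}$ for $i\ge2$, and kills each $e_{\alpha_1}$. An adapted matrix need not be $B$-conjugate to such a matrix, but the following is enough.

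\begin{lem}\label{lem:degenerate}
Let $X$ be adapted, with level function $a$. There is a string decomposition for $a$ whose matrix $X_0$ satisfies $\dim Q(X)\le\dim Q(X_0)$.
\end{lem}

\begin{proof}
Let $E_j:=\spn\{e_p:a(p)=j\}$, and let $X_1$ be the component of $X$ that maps each $E_j$ to $E_{j-1}$. Since $X$ is adapted, $X_1$ is injective on $E_j$ for $j\ge2$. So the spaces $E_j$ have bases $f_{1,j},\dots,f_{d_j,j}$ with $X_1f_{i,j}=f_{i,j-1}$ for $j\ge2$.

Apply Gaussian elimination to the vectors $e_p$ of level $j$, in increasing order of $p$. This produces vectors $v_p\in(E_j\cap F_p)\setminus F_{p-1}$ of the form
\[v_p=f_{\iota(p),j}+\text{a combination of the $f_{i,j}$ with $i<\iota(p)$},\]
where $\iota$ is a bijection from the positions of level $j$ to $\{1,\dots,d_j\}$. For $j\ge2$, let $p^-$ be the position of level $j-1$ with $\iota(p^-)=\iota(p)$. Then
\[X_1v_p=v_{p^-}+\text{a combination of the $v_o$ with $a(o)=j-1$ and $\iota(o)<\iota(p)$}.\]
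The change of basis from $(e_p)$ to $(v_p)$ lies in $B$ and preserves every $E_j$. It normalizes $\U$, $\I$ and $\NN$, so we may assume that $v_p=e_p$. As $X\in\U$, we have $p^-<p$. Hence the fibers of $\iota$ form a string decomposition. Let $X_0$ be its matrix.

Put $w(p):=n\,a(p)+\iota(p)$. The nonzero entries $(o,p)$ of $X_0$ have $w(p)-w(o)=n$, and those of $X-X_0$ have $w(p)-w(o)>n$. So with $\tau=\diag(t^{-w(p)})$, the matrix $X_t:=t^{-n}\tau X\tau^{-1}$ is a polynomial in $t$ with constant term $X_0$. For $t\ne0$ we have $\dim Q(X_t)=\dim Q(X)$. The dimension of a cokernel is upper semicontinuous, and the lemma follows.
\end{proof}

\section{Strings and records}\label{sec:strings}

Throughout this section we fix a string decomposition with matrix $X_0$. Let
\[\rho(p):=\#\{o<p:a(o)=a(p)\}.\]
On the positions of level $j$, the function $\rho$ takes each of the values $0,\dots,d_j-1$ once.

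\subsection{Defining records}

\begin{defn}
Let $\alpha$ and $\beta$ be strings, possibly equal. The \emph{lead} of the position $\beta_j$ over $\alpha$ is $j-\#\{i:\alpha_i<\beta_j\}$. We call $\beta_j$ a \emph{record against $\alpha$} if its lead is greater than $2$, and greater than the leads of $\beta_1,\dots,\beta_{j-1}$ over $\alpha$.
\end{defn}

\begin{exmp}
Let $\alpha=\{1,6\}$ and $\beta=\{2,3,4,5,7,8\}$. The leads of the elements of $\beta$ over $\alpha$ are $0,1,2,3,3,4$, so the records against $\alpha$ are the positions $5$ and $8$. The lead of a position over its own string is always $1$.
\end{exmp}

Filter $\U$ by the spaces $\U^{\ge p}$ of matrices supported in columns $p,\dots,n$. Let $z(p)$ be the dimension of the image of $\U^{\ge p}$ in $Q(X_0)$ modulo the image of $\U^{\ge p+1}$. Then $\dim Q(X_0)=\sum_p z(p)$.

\begin{lem}\label{lem:column}
Let $p$ be a position.
\begin{enumerate}
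\item We always have $z(p)\le c$.
\item If $a(p)\le2$, then $z(p)\le\#\{o<p:a(o)\le2\}$.
\item If $a(p)\ge3$, then $z(p)\le\rho(p)+\#\{\alpha: p\text{ is not a record against }\alpha\}$.
\end{enumerate}
\end{lem}

\begin{proof}
At most $c$ of the matrix units in column $p$ of $\U$ lie outside $\I$, which gives (1).

Write $p=\beta_j$. Fix a string $\alpha$, and let $h$ be the number of its elements less than $p$. Abbreviate $e_{\alpha_i,\beta_l}$ to $\langle i,l\rangle$, and interpret this as $0$ if $i<1$ or $l>|\beta|$. The string $\alpha$ contributes the units $\langle1,j\rangle,\dots,\langle h,j\rangle$ to column $p$. We have
\begin{align}
[X_0,\langle i,l\rangle]&=\langle i-1,l\rangle-\langle i,l+1\rangle,\label{eq:first}\\
[X_0,[X_0,\langle i,l\rangle]]&=\langle i-2,l\rangle-2\langle i-1,l+1\rangle+\langle i,l+2\rangle.\label{eq:second}
\end{align}
The element \eqref{eq:second} vanishes in $Q(X_0)$ whenever $\alpha_i<\beta_l$. The element \eqref{eq:first} does so if in addition $i<l$.

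Take $l=j$ and work modulo later columns. By \eqref{eq:second}, only $\langle h,j\rangle$ and $\langle h-1,j\rangle$ can survive. So $\alpha$ contributes at most $\min(h,2)$ to $z(p)$, and summing over $\alpha$ gives~(2). If $h<j$, then \eqref{eq:first} removes $\langle h-1,j\rangle$ as well. Exactly $\rho(p)$ strings have $h\ge j$.

To prove (3), it remains to show that $\langle h,j\rangle$ vanishes in $Q(X_0)$ when $p$ is a record against $\alpha$. In that case $j-h\ge3$. For $0\le s<h$, the lead of $\beta_{j-s-1}$ is at most $j-h-1$, which means that $\alpha_{h-s}<\beta_{j-s-1}$. Also $h-s<j-s-1$. So \eqref{eq:first} gives
\[\langle h-s,j-s\rangle=\langle h-s-1,j-s-1\rangle\quad\text{in }Q(X_0).\]
Chaining these equalities, we obtain $\langle h,j\rangle=\langle0,j-h\rangle=0$.
\end{proof}

\subsection{Counting records}
Fix an integer $x\ge0$, and put
\[S:=\{p:a(p)\ge3,\ \rho(p)<x\}.\]
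We will use part (3) of Lemma~\ref{lem:column} on $S$, and part (1) on the other positions of level at least $3$. Strings may overtake one another, so a string can enter and leave $S$ many times. The next lemma shows that $S$ nevertheless contains enough records.

\begin{lem}\label{lem:records}
For every string $\alpha$, the number of positions in $S$ that are not records against $\alpha$ is at most $\sum_{i=1}^{|\alpha|}\min(x,d_{i+2})$.
\end{lem}

\begin{proof}
Read the positions in increasing order. At any moment, let $u_\beta$ be the number of elements of $\beta$ read so far. Let $M_\beta$ be the maximum of $2$ and the leads of those elements over $\alpha$, and set
\[t_\beta:=\min(|\beta|,\ u_\alpha+M_\beta).\]
The lead of the last element read from $\beta$, if there is one, is at least $u_\beta-u_\alpha$. Hence $u_\beta\le t_\beta$ at all times. For an integer vector $v$ indexed by the strings, define
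\[N(v):=\sum_{j\ge3}\min\bigl(x,\ \#\{\beta:v_\beta\ge j\}\bigr).\]
Equivalently, $N(v)$ is the largest sum of at most $x$ of the numbers $\max(v_\beta-2,0)$. At the start every $t_\beta\le2$, so $N(t)=0$. At the end $t_\beta=|\beta|$, so $N(t)=\sum_{j\ge3}\min(x,d_j)=|S|$. We examine how this increase comes about.

First suppose that we read $\alpha_i$. No $M_\beta$ changes, and $u_\alpha$ passes from $i-1$ to $i$. Each $t_\beta$ grows by at most one, and it grows only if $|\beta|\ge i+M_\beta\ge i+2$. There are $d_{i+2}$ strings of length at least $i+2$. So $N(t)$ grows by at most $\min(x,d_{i+2})$.

Now suppose that we read $p=\beta_j$ with $\beta\ne\alpha$. If $p$ is not a record against $\alpha$, then $t$ does not change. If it is a record, then $j\ge3$ and its lead is $j-u_\alpha$. The lead of $\beta_{j-1}$ was at least $j-1-u_\alpha$. So $M_\beta$ passes from $j-1-u_\alpha$ to $j-u_\alpha$, and $t_\beta$ passes from $j-1$ to $j$. This raises $N(t)$ by at most one, and only if fewer than $x$ strings $\gamma$ had $t_\gamma\ge j$. In that case fewer than $x$ strings had $u_\gamma\ge j$. This says that $\rho(p)<x$, so $p\in S$.

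Adding up the increments, we find
\[|S|\le\sum_{i=1}^{|\alpha|}\min(x,d_{i+2})+\#\{p\in S:p\text{ is a record against }\alpha\}.\qedhere\]
\end{proof}

The resulting bound depends only on the Jordan type. For a partition $d$, define
\[R_x(d):=g(d_1+d_2)+\sum_{j\ge1}\ \sum_{\rho=0}^{d_{j+2}-1}\phi_x(d_j,\rho)-2\sum_{j\ge1}\binom{d_j}{2},\]
where
\[\phi_x(y,\rho):=\begin{cases}y+\rho&\text{if }\rho<x,\\ c&\text{if }\rho\ge x.\end{cases}\]

\begin{prop}\label{prop:cokernel}
For every integer $x\ge0$, we have $\dim Q(X_0)-2\nu\le R_x(d)$.
\end{prop}

\begin{proof}
There are $d_1+d_2$ positions of level at most $2$. By parts (1) and (2) of Lemma~\ref{lem:column}, they contribute at most $g(d_1+d_2)$ to $\sum_pz(p)$. Each remaining position outside $S$ contributes at most $c$. Finally, part (3) and Lemma~\ref{lem:records} give
\begin{align*}
\sum_{p\in S}z(p)&\le\sum_{p\in S}\rho(p)+\sum_\alpha\sum_{j=1}^{|\alpha|}\min(x,d_{j+2})\\
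&=\sum_{p\in S}\rho(p)+\sum_{j\ge1}d_j\min(x,d_{j+2})
=\sum_{j\ge1}\ \sum_{\rho=0}^{\min(x,d_{j+2})-1}(d_j+\rho).
\end{align*}
The three contributions add up to $R_x(d)+2\nu$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{From partitions to block decompositions}
For a partition $d$, let
\[\widetilde d:=(\dots,d_5,d_3,d_1,d_2,d_4,d_6,\dots).\]
This is a unimodal sequence. Call the pair $(d,x)$ \emph{exact} if $\phi_x(d_j,\rho)=\min(d_j+\rho,c)$ for every term in the definition of $R_x(d)$. For an exact pair, the inner sum in that definition is $g(d_j+d_{j+2})-g(d_j)$. Since $g(y)\le\binom y2$, exactness implies
\begin{equation}\label{eq:exact}
R_x(d)\le g(d_1+d_2)+\sum_{j\ge1}g(d_j+d_{j+2})-3\sum_{j\ge1}g(d_j)=V(\widetilde d\,).
\end{equation}
A given partition need not be exact for any $x$. We arrange exactness by flattening its largest parts.

\begin{lem}\label{lem:flatten}
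For every partition $d$ of $n$ there are an integer $x\ge0$ and a partition $d^*$ of $n$ such that $(d^*,x)$ is exact and $R_x(d)\le R_x(d^*)$.
\end{lem}

\begin{proof}
For a partition $d$, put $x(d):=\max(0,c+1-d_1)$. Let $r=r(d)$ be the number of nonzero parts that are at least $d_1-1$. If $d_{r+3}\le x(d)$, stop. Otherwise $0<d_{r+1}\le d_1-2$, and we move one unit from the last part equal to $d_1$ to the part $d_{r+1}$. The result is again a partition. Each move decreases $\sum_j\binom{d_j}2$, so repeating this procedure leads to a stop, at $d^*$ say. Put $x:=x(d^*)$.

We check that $(d^*,x)$ is exact. If $\rho<x$, then $x=c+1-d^*_1$, and so $d^*_j+\rho\le c$. A term with $\rho\ge x$ occurs only if $d^*_{j+2}>x$, which forces $j\le r(d^*)$. For such a term $d^*_j+\rho\ge d_1^*-1+x\ge c$.

Next we show that $d_{r+3}\ge x$ before every move. A move does not decrease $r$, and it does not affect the parts after $d_{r+1}$. So the quantity $d_{r+3}$ never increases during the procedure, and it suffices to consider the last move. Before that move $d_{r+3}\ge x(d)+1$. Also $x(d)+1\ge x$, because a move lowers $d_1$ by at most one.

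Finally, consider any one move, with $r$ evaluated before it. The parts $d_1,\dots,d_{r+3}$ are at least $x$ both before and after the move. So for $j\le r+1$,
\[\sum_{\rho=0}^{d_{j+2}-1}\phi_x(d_j,\rho)=x\,d_j+\binom x2+c\,(d_{j+2}-x).\]
The move preserves $d_1+\dots+d_{r+1}$ and all the later parts. It therefore changes $R_x(d)$ by the same amount as it changes
\[g(d_1+d_2)-c\,(d_1+d_2)-2\sum_j\binom{d_j}2.\]
The function $g(y)-cy$ is nonincreasing, and the move increases neither $d_1+d_2$ nor $\sum_j\binom{d_j}2$. Hence no move decreases $R_x$.
\end{proof}

\subsection{Bounds on $\kk(G_{n,c}(q))$}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The lower bounds are Proposition~\ref{prop:lower}. For the upper bounds, apply Proposition~\ref{prop:component} to a component of $\mathcal C$ of maximal dimension. Subtracting $2\dim\I$, we obtain an adapted matrix $X$ with
\[\dim\comm(\A)-g(n)\le\dim Q(X)-2\nu.\]
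Let $d$ be the partition given by the levels of $X$, and choose $x$ and $d^*$ by Lemma~\ref{lem:flatten}. Lemma~\ref{lem:degenerate}, Proposition~\ref{prop:cokernel} and \eqref{eq:exact} give
\begin{equation}\label{eq:chain}
\dim\comm(\A)-g(n)\le R_x(d)\le R_x(d^*)\le V(\widetilde{d^*})\le m.
\end{equation}
So $\dim\comm(\A)=g(n)+m$. Now apply Proposition~\ref{prop:count} to the commutator map of $\A$, with $M=2g(n)$. It gives
\[|\comm(\A)(\F_q)|\le2^{g(n)-m}q^{g(n)+m},\]
and \eqref{eq:burnside} completes the proof.
\end{proof}

\begin{rmk}\label{rmk:unimodal}
Equality holds throughout \eqref{eq:chain}. In particular, the maximum defining $m(n,c)$ is attained by a unimodal sequence.
\end{rmk}

\section{The exponent}\label{sec:exponent}

We now prove Theorem~\ref{thm:exponent}, starting with a continuous version of the problem. Let $\gamma(y):=\int_0^y\min(u,1)\,du$. For a nonnegative sequence $d\in\ell^2(\Z)$, put
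\[v(d):=\sum_i\gamma(d_i+d_{i+1})-3\sum_i\gamma(d_i).\]
This is continuous in the $\ell^2$-norm. Since $|g(y)-c^2\gamma(y/c)|\le y/2$, every integer sequence $d$ with sum $n$ satisfies
\begin{equation}\label{eq:scaling}
V(d)=c^2v(d/c)+O(n).
\end{equation}

\begin{prop}\label{prop:shape}
Let $L>0$. The maximum of $v$ over finitely supported nonnegative sequences with sum $L$ is $\Phi(L)$. It is attained by a sequence supported on $O(L+1)$ consecutive indices.
\end{prop}

\begin{proof}
\emph{Existence of a unimodal maximizer.}
Any nonnegative sequence with sum at most $L$ is an $\ell^2$-limit of finitely supported ones with sum exactly $L$. So we may take the supremum over this larger class.

Let $c\to\infty$ with $n/c\to L$. Take the unimodal sequences of Remark~\ref{rmk:unimodal}, place their modes at $0$, and divide them by $c$. Their $i$th terms are at most $(n/c)/(|i|+1)$, so a subsequence converges in $\ell^2$ to a unimodal sequence $d$ with sum at most $L$. Any fixed finitely supported sequence with sum $L$ can be scaled and rounded to an integer sequence with sum $n$. By \eqref{eq:scaling}, it follows that $d$ attains the supremum.

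\emph{First-order conditions.}
Put $\sigma_i:=\min(d_i+d_{i+1},1)$. There is a Lagrange multiplier $\mu\ge0$, equal to $0$ if $\sum d_i<L$, such that
\begin{equation}\label{eq:kkt}
\sigma_{i-1}+\sigma_i-3\min(d_i,1)\le\mu,\qquad\text{with equality if }d_i>0.
\end{equation}
The support of $d$ is an interval. If it were infinite, we would have $\mu=0$, and $d_{i-1}+d_{i+1}=d_i$ far out in the support. Two consecutive such equations give $d_{i-1}+d_{i+2}=0$, which is impossible. So we may take the support to be $\{1,\dots,t\}$.

From \eqref{eq:kkt} at $i=0$ we get $\mu>0$, and hence $\sum d_i=L$. It follows that
\[\sigma_{i-1}+\sigma_i=\mu+3d_i\quad\text{and}\quad d_i\le D:=\frac{2-\mu}3\qquad(1\le i\le t),\]
and that $d_1,d_t\le\mu$.

Call the pair $(i,i+1)$ \emph{full} if $d_i+d_{i+1}\ge1$. By unimodality the full pairs are consecutive. A term that belongs to two full pairs equals $D$. Put $b:=d_1$ and
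\[(y_1,\dots,y_6):=(b,\ b+\mu,\ 2\mu,\ 2\mu-b,\ \mu-b,\ 0).\]
Suppose that $i\le t$ and that no pair before $(i,i+1)$ is full. Then the equations above give $d_j=y_j$ for $j\le i$, and $\sigma_i=y_i+y_{i+1}$. These sums are, in order,
\begin{equation}\label{eq:sums}
2b+\mu,\quad b+3\mu,\quad4\mu-b,\quad3\mu-2b,\quad\mu-b.
\end{equation}

\emph{Case 1: no pair is full.}
Then $d=y$, so $L=6\mu$ and $v(d)=3\mu^2=L^2/12$. The second and third sums in \eqref{eq:sums} add up to $7\mu$, so $L<12/7$. Conversely, for every $L\le12/7$ the choice $\mu=L/6$, $b=\mu/2$ makes all the sums at most $1$, and gives the value $L^2/12$.

\emph{Case 2: some pair is full.}
Let $(i,i+1)$ be the first full pair, and call $(d_1,\dots,d_i)$ the left \emph{arm}. Define the right arm symmetrically. The sums \eqref{eq:sums} decrease from the third one on, so $i\le3$. If $i=1$, then $2b+\mu=1$ and $b\le\mu$ give $b\le1/3\le\mu$. Then $d_1+d_2\le b+D\le8/9$, a contradiction. So each arm, read from the outside, is one of
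\[\text{short: }(1-3\mu,\ 1-2\mu),\qquad\text{long: }(4\mu-1,\ 5\mu-1,\ 2\mu).\]
In both cases $1/4\le\mu\le2/7$. For a short arm this follows from $b\le\mu$ and $1-2\mu+D\ge1$. For a long arm it follows from $b>0$ and $7\mu-1<1$. Between the arms there are $s\ge0$ terms, all equal to $D$.

The arms cannot both be long. If they were, add $\varepsilon(2,3,1)$ to one arm and subtract it from the other, reading each from the outside. This preserves the sum, so the first-order change in $v$ vanishes. For small $\varepsilon$, each arm contributes
\[\Bigl(\tfrac12(2^2+5^2+4^2)-\tfrac32(2^2+3^2+1^2)\Bigr)\varepsilon^2=\tfrac32\varepsilon^2\]
beyond first order, and the full pairs contribute a nonnegative amount because $\gamma$ is convex. This contradicts maximality.

A full pair contributes $(d_i-\frac14)+(d_{i+1}-\frac14)$ to $v$. Splitting it in this way, we find the following contributions.
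\[\renewcommand{\arraystretch}{1.3}
\begin{array}{l|ccc}
&\text{short arm}&\text{long arm}&\text{each term }D\\\hline
\text{to }L&2-5\mu&11\mu-2&\frac13(2-\mu)\\
\text{to }v&\frac14-\frac52\mu^2&\frac{11}2\mu^2-\frac14&\frac16(1-\mu^2)
\end{array}\]
With two short arms,
\begin{equation}\label{eq:shortshort}
3L=2s+12-(s+30)\mu,\qquad 6v(d)=s+3-(s+30)\mu^2.
\end{equation}
With one arm of each kind,
\begin{equation}\label{eq:shortlong}
3L=2s+(18-s)\mu,\qquad 6v(d)=s+(18-s)\mu^2.
\end{equation}
If $s=0$, then \eqref{eq:shortshort} requires $\mu=1/4$, because the middle pair must be full. Both possibilities then give $L\le12/7$ and $v(d)=L^2/12$, as in Case~1.

If $s\ge1$, then every $\mu\in[1/4,2/7]$ yields a nonnegative sequence with the stated sum and value. Eliminating $\mu$ gives \eqref{eq:typeA}, and gives \eqref{eq:typeB} when $s\le17$. Their ranges lie in $[12/7,\infty)$, and the value at $L=12/7$ is $L^2/12$.

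It remains to discard \eqref{eq:shortlong} for $s\ge18$. At $\mu=1/4$ it coincides with \eqref{eq:shortshort}. For $s=18$ neither $L$ nor $v$ depends on $\mu$, so it gives nothing new. For $s>18$ its range of $L$ lies inside that of \eqref{eq:shortshort}. In both families $v$ is a quadratic function of $L$ with derivative $\mu$, so the two agree to first order at their common endpoint. The second derivative is $-3/(s-18)$ for \eqref{eq:shortlong} and $-3/(s+30)$ for \eqref{eq:shortshort}. Hence \eqref{eq:shortlong} is never the larger.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exponent}]
(1) The upper bound follows from \eqref{eq:scaling} and Proposition~\ref{prop:shape}. For the lower bound, multiply a maximizer for $L=n/c$ by $c$, and round its partial sums down to integers. This changes $O(n/c)$ terms, each by at most $1$. The partial derivatives of $c^2v(d/c)$ are $O(c)$, so the loss is $O(n)$.

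(2) When $c=n-1$ we have $g(y)=\binom y2$ for all $y\le n$. Hence
\[V(d)=\sum_id_id_{i+1}-\frac12\sum_id_i^2+\frac n2=n^2v(d/n)+\frac n2\le\frac{n(n+6)}{12},\]
because $\Phi(1)=1/12$. Write $n=6s+r$ with $0\le r\le5$, and add $1$ to the first $r$ terms of $(s,2s,2s,s,0)$. The resulting sequence has
\[V=3s^2+sr+3s+\max(r-1,0)=\lfloor n(n+6)/12\rfloor.\]

(3) The function $g$ is convex, so $2g(d_i+d_{i+1})\le g(2d_i)+g(2d_{i+1})$. For $y>c$ we have $g(2y)-3g(y)=c(c+1-y)\le0$. Therefore
\[V(d)\le\sum_i\bigl(g(2d_i)-3g(d_i)\bigr)\le\beta_c\,n.\]
Conversely, let $y$ attain the maximum defining $\beta_c$. Taking $\lfloor n/y\rfloor$ blocks of size $y$, followed by one smaller block, gives $V=\beta_c\,n-O(c^2)$. Finally,
\[\frac{g(2y)-3g(y)}y=\begin{cases}\dfrac y2+O(1)&\text{if }y\le c/2,\\[2mm]
2c-\dfrac{3y}2-\dfrac{c^2}{2y}+O(1)&\text{if }c/2\le y\le c.\end{cases}\]
The main term is largest at $y=c/\sqrt3$, where it equals $(2-\sqrt3)c$.
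\end{proof}

\begin{exmp}
For $c=1,\dots,6$ the growth rates $\beta_c$ are $1,\ 1,\ \frac32,\ \frac53,\ 2,\ \frac94$. For $n=6$ and $c=3$, the sequence $(1,2,2,1)$ has $V=6$. So the class three quotient of $U_6(q)$ already has a class number of the same order $q^6$ as the whole group.
\end{exmp}

\section{Final remarks}

\subsection{}\label{ss:fixed}
Theorem~\ref{thm:main} determines $\log_q\kk(G_{n,c}(q))$ up to an additive error of at most $g(n)/\log_2q$. For the full group it gives
\[\frac1{12}\le\liminf_{n\to\infty}\frac{\log_q\kk(U_n(q))}{n^2}\le\limsup_{n\to\infty}\frac{\log_q\kk(U_n(q))}{n^2}\le\frac1{12}+\frac5{12\log_2q}.\]
This improves on the bound of \cite{Soffer} for $q\ge47$, but it does not prove Soffer's conjecture for any fixed $q$. The obstacle is that the pencil in Proposition~\ref{prop:component} need not have a general member defined over a small field. We expect that $\kk(G_{n,c}(q))=q^{m(n,c)+o(nc)}$ as $c\to\infty$, uniformly in $n$ and $q$.

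\subsection{}
We have not assumed that the class numbers are polynomials in $q$, and \cite{PS} gives reasons to doubt that they always are. Whenever $\kk(G_{n,c}(q))$ is a polynomial, its degree is $m(n,c)$. For $c=n-1$ our results give the exponent in Lim's conjecture \cite[Conjecture~1.5]{Lim1}, though not the leading coefficient. That would require the equality cases of \eqref{eq:chain}.

\subsection{}
Soffer's gap arrays \cite{Soffer} bound the centralizer of every matrix of a given Jordan type. We bound it only at a general point of a component, where \eqref{eq:KT} is available. The interleaving of two strings also plays a central role in \cite{Lim2}. There the strings are the parts of a set partition indexing a supercharacter, whereas ours are Jordan chains.

\subsection{}
Propositions~\ref{prop:lower} and~\ref{prop:component} and Lemma~\ref{lem:degenerate} have the same proofs when $\I$ is any $B$-stable ideal of $\U$. The constant width $c$ is used from Lemma~\ref{lem:column}(1) onward, where it allows a single threshold $x$ to serve at every level. It is natural to ask whether block decompositions give the correct exponent for the quotient of $U_n(q)$ by every normal pattern subgroup. The subgroups $U_{n,c}(q)$ themselves, for which upper bounds are given in \cite{Soffer}, are not covered by our argument.

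\end{document}
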